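\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,esint,enumerate,hyperref}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\mm}{\mathfrak{m}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Capa}{Cap}
\DeclareMathOperator{\tr}{tr}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}{Claim}[section]
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Sharp hitting estimates]{Sharp hitting estimates on manifolds with nonnegative Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that on every complete manifold of dimension $n\geq 3$ with nonnegative Ricci curvature, Brownian motion hits a compact set with probability at least half its Martin capacity. This is the optimal Euclidean constant, and no noncollapsing is needed. If the asymptotic volume ratio $\theta$ is positive, the probability is at most $1+C(n)(\theta^{-1}-1)$ times the capacity. This has the optimal order on every such manifold, and the natural guess that $\theta^{-1}$ suffices is false in every dimension. Both bounds have finite time versions. As an application we obtain the optimal linear rate in Colding's volume stability theorem for manifolds with almost Euclidean volume growth.
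\end{abstract}
\maketitle

\section{Introduction}

Kakutani \cite{Kak} identified the compact subsets of $\R^n$, $n\geq3$, that Brownian motion can hit as those of positive Newtonian capacity. Benjamini-Pemantle-Peres \cite{BPP} turned this into the optimal inequality
\begin{equation}\label{BPP}
\tfrac12\Capa_K(A)\leq \PP_{x_0}[\tau_A<\infty]\leq \Capa_K(A).
\end{equation}
Here $\tau_A=\inf\{t>0:X_t\in A\}$, and the Martin capacity is
\[
\Capa_K(A)=\Big[\inf_{\nu(A)=1}\iint K\,d\nu\,d\nu\Big]^{-1},\qquad K(x,y)=\Big(\frac{d(x_0,y)}{d(x,y)}\Big)^{n-2},
\]
with $K=\infty$ on the diagonal. Choi-Haslhofer \cite[Theorem 1.1]{CH} extended \eqref{BPP} to manifolds with $\Ric\geq0$, with constants $1/(2\Lambda)$ and $\Lambda$ (see also \cite{GS} for earlier hitting estimates on manifolds, and \cite{CH2} for Ricci flow). Their $\Lambda$ is the product of an inverse volume ratio, a constant from the Li-Yau heat kernel bound, and a factor for the time horizon. Thus both of their bounds degenerate under collapse, and neither approaches \eqref{BPP} as the volume ratio tends to one. We show that the volume plays no role in the lower bound, and we determine the order of its contribution to the upper bound.

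Throughout, $(M^n,g)$ is a complete connected manifold with $n\geq3$ and $\Ric\geq0$. Brownian motion $X_t$ has generator $\Delta$ and heat kernel $p_t$, and $C$ denotes constants depending only on $n$. For $0<T<\infty$ and $s\geq 0$ set
\[
\theta(x,T)=\inf_{y\in B(x,\sqrt T)}\frac{\Vol B(y,\sqrt T)}{\omega_nT^{n/2}},\qquad
\eta(s)=\frac{1}{\Gamma(\frac n2-1)}\int_0^s\xi^{\frac n2-2}e^{-\xi}\,d\xi .
\]
Let $\theta(x,\infty)=\lim_{r\to\infty}\Vol B(x,r)/(\omega_nr^n)$ be the asymptotic volume ratio.

\begin{theorem}\label{thm_hit}
Let $A\subseteq M$ be compact, $x_0\in M$ and $0<T\leq\infty$. Put $\theta=\theta(x_0,T)$ and $\eta_A=\eta(\max_{y\in A}d(x_0,y)^2/4T)$. Then
\begin{equation}\label{main}
\frac{1-\eta_A}{2}\Capa_K(A)\leq \PP_{x_0}[\tau_A<T]\leq\Big(1+C\,\frac{1-\theta+\eta_A}{\theta}\Big)\Capa_K(A).
\end{equation}
In particular, with $\theta$ the asymptotic volume ratio,
\begin{equation}\label{main_inf}
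\tfrac12\Capa_K(A)\leq \PP_{x_0}[\tau_A<\infty]\leq\big(1+C(\theta^{-1}-1)\big)\Capa_K(A).
\end{equation}
The upper bound is asserted only for $\theta>0$. The lower bound holds also for $\theta=0$.
\end{theorem}

\begin{remark}
By volume comparison, $\theta(x_0,T)$ is at least $2^{-n}$ times the volume ratio of $B(x_0,\sqrt T)$. Hence the upper constant in \eqref{main} never exceeds a dimensional multiple of the one in \cite{CH}, and unlike the latter it stays bounded as $\operatorname{diam}A\to\infty$.
\end{remark}

The upper bound rests on an estimate for the Green function. Let $c_n=n(n-2)\omega_n$, $G_T=c_n\int_0^Tp_t\,dt$ and $G=G_\infty$, so that $G(x,y)=|x-y|^{2-n}$ on $\R^n$.

\begin{theorem}\label{thm_green}
For $x\neq y$ and $T\leq\infty$, writing $d=d(x,y)$ and $\theta=\theta(x,T)$, we have
\[
d^{n-2}G_T(x,y)\leq 1+C\,\frac{1-\theta+\eta(d^2/4T)}{\theta}.
\]
\end{theorem}

For $T=\infty$ it is classical that $1\leq d^{n-2}G\leq C/\theta$ \cite{CY,LY}, and that $d^{n-2}G\to1/\theta$ as one point goes to infinity \cite{CM,LTW}. The new feature is an error that is linear in $1-\theta$, uniformly in both points.

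The asymptotics just quoted suggest that the upper constant in \eqref{main_inf} should be exactly $1/\theta$. The next proposition refutes this, and shows that \eqref{main_inf} is sharp. Let $\Lambda(M)$ be the least constant such that $\PP_{x_0}[\tau_A<\infty]\leq\Lambda(M)\Capa_K(A)$ for all $x_0$ and all compact $A$.

\begin{proposition}\label{prop_sharp}
\begin{enumerate}[(i)]
\item On no manifold can the constant $\frac12$ in \eqref{main_inf} be increased.
\item If $\theta>0$, then $\Lambda(M)=\sup_{x\neq y}d(x,y)^{n-2}G(x,y)$, and
\[
\theta^{-1}-1\leq\Lambda(M)-1\leq C(\theta^{-1}-1).
\]
\item For every $n\geq3$ and $\theta\in(\frac12,1)$ there is an $M^n$ with nonnegative sectional curvature and asymptotic volume ratio $\theta$ such that
\[
\Lambda(M)\geq2-(2-\theta^{-1})\sin^{n-2}(\pi\theta/2)>\theta^{-1}.
\]
\end{enumerate}
\end{proposition}

By (iii), the constant $C$ in \eqref{main_inf} must tend to infinity with $n$. We do not determine its best value.

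\bigskip

The method also answers a purely geometric question: how close to Euclidean space is a manifold whose volume growth is almost Euclidean? Colding \cite{Col} proved that its balls are Gromov-Hausdorff close to Euclidean balls. The quantitative results of this kind that we know under Ricci bounds have small exponents depending on the dimension, see \cite{Aub,HLZ} and the references there. For nonnegative \emph{sectional} curvature, Hu \cite[Section 3]{Hu} recently obtained a linear, and even bi-Lipschitz, estimate from the convexity of Busemann functions. We obtain the linear rate for Ricci curvature. Write $\BB_r$ for the Euclidean ball of radius $r$ about the origin.

\begin{theorem}\label{thm_GH}
If $M$ has asymptotic volume ratio $\theta$, then for all $p\in M$ and $r>0$,
\[
d_{GH}(B(p,r),\BB_r)\leq C(1-\theta)\,r .
\]
The linear rate is optimal.
\end{theorem}

In Section \ref{sec_hit} we deduce Theorem \ref{thm_hit} from Theorem \ref{thm_green}. The upper bound uses the entrance decomposition of \cite{BPP,CH}. For the lower bound, we replace their second moment argument by a submartingale built from the equilibrium measure. Section \ref{sec_green} proves Theorem \ref{thm_green}. Its main step shows that if the volume deficit is $\eps$, then the distance function is within $C\eps$ of the distance of a smooth metric with $|\Ric|\leq C\eps$. We construct harmonic coordinates in the manner of Cheeger-Colding \cite{CC} and Cheeger-Jiang-Naber \cite{CJN}, keeping all errors linear in $\eps$. These coordinates are in general only bi-H\"older, and lengths may be distorted by $\eps$ at each of many scales. We sum the distortions along a segment by averaging a monotonicity formula for the linearized scalar curvature. A formula of this type is used in \cite{Hu}, and the averaging is analogous to Simon's estimates near cylindrical minimal cones \cite{Sim}. Section \ref{sec_app} proves Proposition \ref{prop_sharp} and Theorem \ref{thm_GH}.

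\section{Proof of the hitting estimate}\label{sec_hit}

Write $d_y=d(\cdot,y)$, and let
\[
q_t(r)=(4\pi t)^{-n/2}e^{-r^2/4t},\qquad \Phi_t(r)=c_n\int_0^tq_s(r)\,ds=r^{2-n}\big(1-\eta(r^2/4t)\big).
\]
For $r>0$ both functions are decreasing in $r$ and solve the radial Euclidean heat equation. By Laplace comparison, $q_t(d_y)$ is a subsolution of the heat equation on $M$, and $\Phi_t(d_y)$ is one on $M\setminus\{y\}$. The bounds of Cheeger-Yau \cite{CY} and Li-Yau \cite{LY} give, for $t\leq T$,
\begin{equation}\label{heat}
q_t(d(x,y))\leq p_t(x,y)\leq \frac{C}{\theta(x,T)}\,t^{-n/2}e^{-d(x,y)^2/5t}.
\end{equation}
Note also that $\eta(r^2/4T)$ is comparable to $\min\{1,r/\sqrt T\}^{n-2}$.

\begin{proof}[Proof of Theorem \ref{thm_hit}]
Since $\theta(x_0,T)\geq\theta(x_0,\infty)$, the case $T=\infty$ follows by letting $T\to\infty$. So let $T<\infty$. We may assume $x_0\notin A$. Indeed, points are polar and measures of finite energy have no atoms, so the hitting probability and the capacity of $A\setminus B(x_0,\delta)$ converge to those of $A$ as $\delta\to0$.

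We begin with the lower bound. Assume $\Capa_K(A)>0$, and let $E=1/\Capa_K(A)$. The kernel $\frac12(K(x,y)+K(y,x))$ is symmetric and lower semicontinuous on $A\times A$. Hence some probability measure $\nu$ attains the energy $E$, and its potential is at most $E$ on $\operatorname{spt}\nu$ (see \cite{Fug}). Since $K\geq0$, it follows that
\begin{equation}\label{frostman}
\int K(x,y)\,d\nu(y)\leq2E\qquad\text{for all }x\in\operatorname{spt}\nu .
\end{equation}
Fix $\delta>0$. By Egorov's theorem there is a compact $S\subseteq\operatorname{spt}\nu$ with $\nu(S)\geq1-\delta$ such that $\int_{B(x,r)}d_x^{2-n}d\nu\to0$ as $r\to0$, uniformly for $x\in S$. If $x\in M$ and $x'$ is a nearest point of $S$, then $d_{x'}\leq2d_x$ on $S$. Hence $\int_{S\cap B(x,r)}d_x^{2-n}d\nu\to0$ uniformly for $x\in M$. Therefore
\[
W(x,t)=\int_Sd(x_0,y)^{n-2}\,\Phi_t(d(x,y))\,d\nu(y)
\]
is bounded and continuous on $M\times[0,T]$. It vanishes at $t=0$, and $W\leq2E$ on $S\times[0,T]$ by \eqref{frostman}.

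By It\^o's formula for the radial process \cite{Ken} and Laplace comparison, each $\Phi_{T-t}(d(X_t,y))$ is a local submartingale. So $W(X_t,T-t)$ is a submartingale until $X$ comes within $1/j$ of $S$. Optional stopping and $j\to\infty$ give
\[
(1-\eta_A)(1-\delta)\leq W(x_0,T)\leq2E\,\PP_{x_0}[\tau_S<T]\leq 2E\,\PP_{x_0}[\tau_A<T].
\]
Letting $\delta\to0$ proves the lower bound.

For the upper bound, let $P_t$ be the heat semigroup and put
\[
U_t(x,y)=G_t(x,y)+(P_td_y^{2-n})(x).
\]
The subsolution property gives $P_t(q_s(d_y))\geq q_{s+t}(d_y)$. Integrating in $s$ and using \eqref{heat}, we get $U_t(x,y)\geq d(x,y)^{2-n}$ for all $t$. Let $\tau=\tau_A$, and let $\beta$ be the law of $X_\tau$ on the event $\{\tau<T\}$. By the strong Markov property, for every $y\in A$,
\begin{equation}\label{entrance}
U_T(x_0,y)\geq\EE_{x_0}[U_{T-\tau}(X_\tau,y);\tau<T]\geq\int d(x,y)^{2-n}d\beta(x).
\end{equation}
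Set $r=\max\{d(x_0,y)/2,\sqrt T\}$. Outside $B(y,r)$ we have $d_y^{2-n}\leq r^{2-n}$. Inside, \eqref{heat} gives $p_T(x_0,\cdot)\leq C\theta^{-1}r^{-n}$. Thus $(P_Td_y^{2-n})(x_0)\leq C\theta^{-1}r^{2-n}$. Together with Theorem \ref{thm_green} and \eqref{entrance}, this yields
\[
\int K(x,y)\,d\beta(x)\leq d(x_0,y)^{n-2}U_T(x_0,y)\leq\Lambda:=1+C\,\frac{1-\theta+\eta_A}{\theta}.
\]
Integrating against $d\beta(y)$ shows that $\beta/\beta(A)$ has energy at most $\Lambda/\beta(A)$. Hence $\PP_{x_0}[\tau<T]=\beta(A)\leq\Lambda\Capa_K(A)$.
\end{proof}

\section{Proof of the Green function estimate}\label{sec_green}

In Sections \ref{sec_charts} and \ref{sec_dist}, $0<\eps\leq\eps_0(n)$ is small, and we assume
\begin{equation}\label{vol}
\Vol B(q,s)\geq(1-\eps)\omega_ns^n .
\end{equation}
For a statement at scale $r$ about a point $p$, this is required for $q\in B(p,Lr)$ and $s\leq Lr$, where $L=10^5$.

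We freely use the Poincar\'e and mean value inequalities, the Cheng-Yau gradient estimate, and the cutoff functions of \cite{CC}, which have $|\Delta\chi|\leq Cr^{-2}$ at scale $r$. The Dirichlet Green function of $\Omega=B(p,r)$, normalized by $-\Delta G_\Omega(\cdot,w)=c_n\delta_w$, satisfies the standard bounds
\begin{equation}\label{GO}
\begin{gathered}
G_\Omega(p,\cdot)\geq d_p^{2-n}-r^{2-n},\qquad G_\Omega(z,w)\leq Cd(z,w)^{2-n},\\
|\nabla_zG_\Omega(z,w)|\leq Cd(z,w)^{1-n}\quad\text{for }z\in B(p,3r/4).
\end{gathered}
\end{equation}
They follow from Laplace comparison, the Sobolev inequality and the gradient estimate, respectively. We also need the following compactness statement \cite{Col}, \cite[Theorem 4.4]{AH}.
\begin{enumerate}
\item[(C)] Along any sequence with $\eps\to0$, the balls in question converge to Euclidean balls in the measured Gromov-Hausdorff sense. Uniformly bounded harmonic functions on them subconverge, locally uniformly and locally strongly in $W^{1,2}$, to a Euclidean harmonic function.
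\end{enumerate}

By Laplace comparison, $\mu_y=2n-\Delta d_y^2$ is a nonnegative measure, and
\[
\Delta d_y^{2-n}=-c_n\delta_y+\sigma_y,\qquad\text{where }\sigma_y=\tfrac{n-2}{2}d_y^{-n}\mu_y .
\]
Testing this equation with $(1-d_y^n/s^n)_+$ gives (cf.\ \cite[Section 2]{HLZ})
\begin{equation}\label{mass}
\int\Big(1-\frac{d_y^n}{s^n}\Big)_+d\sigma_y=c_n\Big(1-\frac{\Vol B(y,s)}{\omega_ns^n}\Big)\leq c_n\eps .
\end{equation}
The main task is to show that $\mu_y$ does not concentrate near a second point $x$.

\subsection{Harmonic charts with linear error}\label{sec_charts}

Let $\Gamma_2(f)=|\nabla^2f|^2+\Ric(\nabla f,\nabla f)$, a nonnegative quadratic form in $f$. For a harmonic map $u$ into $\R^n$, put $\Gamma_2(u)=\sum_i\Gamma_2(u_i)$ and define the matrices
\[
a^{ij}=\langle\nabla u_i,\nabla u_j\rangle-\delta^{ij},\qquad m=\Delta a .
\]
By Bochner's formula, $m\geq0$ and $\tr m=2\Gamma_2(u)$. A \emph{chart at scale $r$ about $p$} is a harmonic map $u:B(p,4r)\to\R^n$ with
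\begin{equation}\label{chart}
u(p)=0,\qquad|\nabla u|\leq C,\qquad\fint_{B(p,4r)}\big(r^2\Gamma_2(u)+|a|^2\big)\leq C\eps .
\end{equation}
The mean value inequality gives $|\nabla u_i|^2\leq1+C\sqrt\eps$ on $B(p,3r)$. So on this ball a chart is a $\delta$-splitting map and, by (C), a $\delta r$-Gromov-Hausdorff approximation to $\BB_{3r}$, where $\delta\to0$ as $\eps\to0$. The canonical Reifenberg theorem \cite[Theorem 7.10]{CJN}, whose proof applies to any such splitting map (see also \cite[Theorems 1.5 and 1.8]{HH}), gives the following.
\begin{enumerate}
\item[(R)] The restriction of $u$ to $B(p,r)$ is a diffeomorphism onto its image, and $d(y,z)\leq Cr^{1/2}|u(y)-u(z)|^{1/2}$ on this ball.
\end{enumerate}

The next two lemmas are variants of the sharp cone-splitting and transformation theorems of \cite{CJN}. We prove them directly.

\begin{lemma}\label{lem_chart}
There is a chart at scale $r$ about $p$.
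\end{lemma}

\begin{proof}
Let $r=1$ and $B_s=B(p,s)$. Choose $y_0,y_1,\dots,y_n$ corresponding to $0,e_1,\dots,e_n$ under a Gromov-Hausdorff approximation. For $y$ one of these points, let $f=d_y^2$, and solve $\Delta v=2n$ in $B_{16}$ with boundary values $f$. Then $|v|+|\nabla v|\leq C$ on $B_{12}$. The difference $f-v$ is the Green potential of $\mu_y$, so \eqref{GO} and \eqref{mass} give
\begin{equation}\label{L1}
\int_{B_{12}}\big(|f-v|+|\nabla(f-v)|\big)\leq C\eps .
\end{equation}
Since $|\nabla f|^2=4f$ almost everywhere, $|\nabla v|^2-4v$ has norm at most $C\eps$ in $L^1(B_{12})$. Integrating Bochner's formula
\[
\tfrac12\Delta(|\nabla v|^2-4v)=|\nabla^2v-2g|^2+\Ric(\nabla v,\nabla v)
\]
against a cutoff function, we see that the right side has integral at most $C\eps$ over $B_8$.

Let $v_i$ be the solution for $y_i$, and set $u_i=\frac12(v_0-v_i)+\text{const}$, with $u_i(p)=0$. Then $u$ is harmonic and $\int_{B_8}\Gamma_2(u)\leq C\eps$. By the Poincar\'e inequality, $\int_{B_8}|a-a_0|^2\leq C\eps$, where $a_0$ is the mean of $a$. By \eqref{L1} and the gradient bounds, $u$ converges locally uniformly in $B_{12}$ to the Euclidean coordinates as $\eps\to0$. So $a_0$ is small by (C), and $(I+a_0)^{-1/2}u$ is a chart.
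\end{proof}

\begin{lemma}\label{lem_decay}
Let $f$ be harmonic on $B(x,R)$ with $|\nabla f|\leq1$, and set $E(r)=r^{2-n}\int_{B(x,r)}\Gamma_2(f)$. Then $E(r)\leq C(E(R)+\eps)$ for all $r\leq R$.
\end{lemma}

\begin{proof}
By scaling and iteration, it suffices to take $R=1$ and find $\lambda=\lambda(n)<1/16$ with $E(\lambda)\leq\frac12E(1)+C\eps$. Write $B_s=B(x,s)$, and let $u$ be a chart at scale $1$ about $x$. Put $\alpha_i=\fint_{B_1}\langle\nabla f,\nabla u_i\rangle$ and $f_1=f-\alpha\cdot u$. Then
\[
\langle\nabla f_1,\nabla u_i\rangle=\big(\langle\nabla f,\nabla u_i\rangle-\alpha_i\big)-(a\alpha)_i .
\]
By the Poincar\'e inequality and \eqref{chart}, the square of this has integral at most $C(E(1)+\eps)$ over $B_1$. Distinguishing the cases $|a|\leq\frac12$ and $|a|>\frac12$, we have
\[
|\nabla f_1|^2\leq2\sum_i\langle\nabla f_1,\nabla u_i\rangle^2+C|a|^2 .
\]
By the mean value inequality, $\delta=\sup_{B_{1/2}}|\nabla f_1|$ therefore satisfies $\delta^2\leq C(E(1)+\eps)$. Clearly also $\delta\leq C$.

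If $\delta>0$, apply (C) to $(f_1-f_1(x))/\delta$, and Taylor's theorem to the limit. For $\eps$ small depending on $\lambda$, we obtain $b\in\R^n$ with $|b|\leq C\delta$ such that $f_2=f_1-f_1(x)-b\cdot u$ satisfies $|f_2|\leq C\lambda^2\delta$ on $B_{4\lambda}$. Here $C$ is independent of $\lambda$. If $\delta=0$, take $b=0$. The gradient estimate gives $|\nabla f_2|\leq C\lambda\delta$ on $B_{2\lambda}$. Bochner's formula with a cutoff then gives $\lambda^{2-n}\int_{B_\lambda}\Gamma_2(f_2)\leq C\lambda^2\delta^2$. Since $\Gamma_2(f)\leq2\Gamma_2(f_2)+C\Gamma_2(u)$, we conclude that
\[
E(\lambda)\leq C\lambda^2(E(1)+\eps)+C\lambda^{2-n}\eps .
\]
Now fix $\lambda$ with $C\lambda^2\leq\frac12$.
\end{proof}

\begin{lemma}\label{lem_split}
Let $u$ be a chart at scale $R$ about $p$, and let $\Omega=B(p,R)$. Then
\begin{equation}\label{morrey}
\int_{B(z,r)}\tr m\,dV\leq C\eps r^{n-2}\qquad\text{for }z\in\Omega,\ r\leq2R .
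\end{equation}
Moreover, $a=k-h$ on $\Omega$, where $h=c_n^{-1}\int_\Omega G_\Omega(\cdot,w)m(w)\,dV(w)\geq0$, the matrix $k$ is harmonic, and for every $q<\infty$,
\begin{equation}\label{hk}
\Big(\fint_\Omega|h|^q\Big)^{1/q}\leq C(n,q)\eps,\qquad\sup_{B(p,0.95R)}\big(|k|+R|\nabla k|\big)\leq C\sqrt\eps .
\end{equation}
\end{lemma}

\begin{proof}
Estimate \eqref{morrey} follows from \eqref{chart} and Lemma \ref{lem_decay}. Let $R=1$. By \eqref{GO},
\[
|h|\leq C\sum_{j\geq-1}h_j,\qquad h_j(z)=2^{j(n-2)}\int_{\Omega\cap B(z,2^{-j})}\tr m\,dV .
\]
We have $\|h_j\|_\infty\leq C\eps$ by \eqref{morrey}, and $\|h_j\|_1\leq C4^{-j}\eps$ by Fubini. So $\|h_j\|_q\leq C4^{-j/q}\eps$, which is summable. Finally, $k=a+h$ is harmonic with $\|k\|_2\leq C\sqrt\eps$, and interior estimates give the rest.
\end{proof}

\subsection{Approximation of the distance function}\label{sec_dist}

Let $u$ be a chart at scale $100$ about $p$. By (R) it is an open embedding of $B(p,100)$, and it is an almost isometry, so its image contains $\BB_{90}$. We identify $\BB_{90}$ with its preimage in $B(p,91)$, and call the coordinates $z$. Then
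\[
g^{-1}=I+a,\qquad dV=\rho\,dz,\qquad\rho=\det(I+a)^{-1/2}\geq1/C .
\]
Convolutions, $\partial$ and $\Delta_0$ refer to the Euclidean structure, and $\chi_r=r^{-n}\chi(\cdot/r)$. Fix a radial $\phi\in C_c^\infty(\BB_1)$ with $\phi\geq0$ and $\int\phi=1$. On $\BB_{80}$ define
\[
\bar a=a*\phi,\qquad\bar g^{-1}=I+\bar a .
\]
By \eqref{chart}, $\|\bar a\|_{C^j}\leq C(n,j)\sqrt\eps$ for all $j$. Let $\bar d$ be the distance of the metric $\bar g$.

\begin{proposition}\label{prop_dist}
On $\BB_{80}$ we have
\[
|\Rm_{\bar g}|^2+|\Ric_{\bar g}|+|\Delta_{\bar g}z^i|\leq C\eps,\qquad\|a-\bar a\|_{L^n(dV)}\leq C\eps .
\]
Moreover, $|d(x,y)-\bar d(x,y)|\leq C\eps$ for all $x,y\in\BB_{10}$.
\end{proposition}

\begin{proof}
Write $a=k-h$ as in Lemma \ref{lem_split}. By \eqref{hk} and (R), $\|k\|_{C^{0,1/2}(\BB_{90})}\leq C\sqrt\eps$. Call a function $Q$ \emph{quadratic} if $|Q|\leq C\rho$ and $Q=F(a,k)$, where $F$ is a fixed function that is smooth near the origin and satisfies $F(0)=0$, $DF(0)=0$. We write $\partial^jQ$ for any finite sum of $j$-th derivatives of quadratic functions. Set
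\[
r_0=\eps^2,\qquad\omega(r)=\eps r^{1/2}+\eps^{5/4},\qquad\text{so that}\quad\int_{r_0}^1\omega(r)\frac{dr}{r}\leq C\eps .
\]

\begin{claim}\label{claim_Q}
Fix $\chi\in C_c^\infty(\BB_1)$ and $j\geq1$. For $r_0\leq r\leq1$ we have on $\BB_{80}$
\[
|Q*\chi_r|\leq C\eps,\qquad|\partial^jQ*\chi_r|\leq Cr^{-j}\omega(r),
\]
where $C$ also depends on $\chi$ and $j$.
\end{claim}

\begin{proof}[Proof of the claim]
The function $F(k,k)$ has $C^{0,1/2}$ norm at most $C\eps$. Since $\partial^j\chi$ has integral zero, $F(k,k)$ satisfies both estimates. Where $|h|\leq\eps^{3/4}$ we have $|Q-F(k,k)|\leq C\eps^{5/4}$. The remaining set has $g$-volume at most $C\eps^{2n+2}$, by \eqref{hk} with $q=8n+8$. On it $|Q-F(k,k)|\leq C\rho$, so it contributes at most $Cr^{-n-j}\eps^{2n+2}\leq Cr^{-j}\eps^2$ to a derivative of order $j\geq0$ of the convolution.
\end{proof}

The coordinates are harmonic, so $\partial_j(\rho g^{ij})=0$, and hence $\rho\Delta_gf=\partial_i\partial_j(\rho g^{ij}f)$ for every $f$. Put $\mm=\rho m\geq0$. The matrices $g^{-1}$, $a$ and $k$ are bounded, and $\rho g^{-1}=I+a-\frac12(\tr a)I+Q$. Therefore
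\begin{equation}\label{lin}
\Delta_0a=\mm+\partial^2Q,\qquad\Delta_0k=\partial^2Q,\qquad\partial_ja^{ij}-\tfrac12\partial_i\tr a=\partial Q .
\end{equation}
The first and third equations imply the approximate Bianchi identity
\begin{equation}\label{bianchi}
\partial_j\mm^{ij}-\tfrac12\partial_i\tr\mm=\partial^3Q .
\end{equation}

Convolve \eqref{lin} with $\phi$. Since $\int\tr\mm\,dz\leq C\eps$, both $\Delta_0\bar a$ and $V^i=\partial_j\bar a^{ij}-\frac12\partial_i\tr\bar a$ are $O(\eps)$ in $C^1$. Up to terms quadratic in $\bar a$ and its derivatives, which are $O(\eps)$, we have $\Delta_{\bar g}z^i=V^i$ and $2(\Ric_{\bar g})_{ij}=\Delta_0\bar a^{ij}-\partial_iV^j-\partial_jV^i$. Also $|\Rm_{\bar g}|\leq C\|\bar a\|_{C^2}$. This proves the first assertion.

Let $\psi\in C_c^\infty(\BB_1)$ be the nonnegative radial function with $\partial_i\psi=-z_i\phi$. Then
\begin{equation}\label{scale}
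\partial_r\phi_r=r\Delta_0\psi_r .
\end{equation}
By \eqref{lin} and Claim \ref{claim_Q}, $|\partial_r(k*\phi_r)|\leq C\omega(r)/r$. Moreover $|k*\phi_{r_0}-k|\leq C\eps^{3/2}$ and $|k*\phi-\bar a|=|h*\phi|\leq C\eps$. Hence $|k-\bar a|\leq C\eps$, and \eqref{hk} gives the $L^n$ estimate. Since $h\geq0$, we also get $g^{-1}\leq(1+C\eps)\bar g^{-1}$. Minimizing $g$-geodesics between points of $\BB_{10}$ stay in $\BB_{80}$, so $d\geq\bar d-C\eps$ on $\BB_{10}$.

For the reverse inequality, let $\gamma$ be the Euclidean segment from $x$ to $y$, with length $\ell$ and unit direction $e$. Integrals over $\gamma$ are with respect to Euclidean length.

\begin{claim}\label{claim_line}
We have $\int_\gamma(\bar a-a*\phi_{r_0})(e,e)\leq C\eps$.
\end{claim}

\begin{proof}[Proof of the claim]
By \eqref{lin}, \eqref{scale} and Claim \ref{claim_Q}, it suffices to show that
\begin{equation}\label{carleson}
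\int_{r_0}^1r\int_\gamma\mm(e,e)*\psi_r\;dr\leq C\eps .
\end{equation}
Consider $\Theta_r=r^2\,\tr\mm*\psi_r\geq0$. We have
\[
\partial_r\Theta_r=2r\,\tr\mm*\psi_r-r\,\tr\mm*\big(\partial_i(z_i\psi)\big)_r .
\]
By \eqref{bianchi} and Claim \ref{claim_Q},
\[
\tr\mm*\big(\partial_i(z_i\psi)\big)_r=2\,\mm^{ij}*\big(\partial_j(z_i\psi)\big)_r+O(\omega(r)/r^2).
\]
Since $\partial_j(z_i\psi)=\delta_{ij}\psi-z_iz_j\phi$, this yields the monotonicity formula
\begin{equation}\label{mono}
\partial_r\Theta_r=2r\,\mm^{ij}*(z_iz_j\phi)_r+O(\omega(r)/r).
\end{equation}
The main term is nonnegative and $\Theta_1\leq C\eps$. Hence $\Theta_r\leq C\eps$ for all $r\in[r_0,1]$.

Now write $z=se+w$ with $w\perp e$, and put $Y=(s\,e\otimes e+e\otimes w+w\otimes e)\psi$. Since $s\phi=-\partial_e\psi$,
\[
(z\otimes z)\phi=(w\otimes w)\phi+(e\otimes e)\psi-\partial_eY .
\]
The first term on the right pairs nonnegatively with $\mm$. So \eqref{mono} gives
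\[
2r\,\mm(e,e)*\psi_r\leq\partial_r\Theta_r+2r^2\partial_e\big(\mm^{ij}*(Y_{ij})_r\big)+C\omega(r)/r .
\]
As $|Y|\leq C\psi$, we have $r^2|\mm^{ij}*(Y_{ij})_r|\leq C\Theta_r\leq C\eps$. Thus the middle term integrates along $\gamma$ to $O(\eps)$. Integrating also in $r$ proves \eqref{carleson}.
\end{proof}

For $|\zeta|\leq r_0$, property (R) gives $d(x,x+\zeta)+d(y,y+\zeta)\leq C\eps$. Hence $d(x,y)\leq C\eps+\int_{\gamma+\zeta}|e|_g$. By Cramer's rule $|e|_g\leq C\rho$, so $|e|_g=1-\frac12a(e,e)+Q$. Averaging in $\zeta$ against $\phi_{r_0}$ and using the two claims, we obtain
\[
d(x,y)\leq\ell-\frac12\int_\gamma(a*\phi_{r_0})(e,e)+C\eps\leq\ell-\frac12\int_\gamma\bar a(e,e)+C\eps .
\]
On the other hand, let $c:[0,1]\to\BB_{11}$ be the minimizing $\bar g$-geodesic from $x$ to $y$. Its Euclidean acceleration is $O(\sqrt\eps\,\ell^2)$, so it is $C\sqrt\eps\,\ell$-close to $\gamma$ in $C^1$. Since $\|\bar a\|_{C^1}\leq C\sqrt\eps$,
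\[
\bar d(x,y)=\int_0^1|\dot c|-\frac12\int_0^1\frac{\bar a(\dot c,\dot c)}{|\dot c|}+O(\eps)\geq\ell-\frac12\int_\gamma\bar a(e,e)-C\eps .
\]
Thus $d\leq\bar d+C\eps$, which completes the proof.
\end{proof}

\subsection{Conclusion of the argument}

\begin{proof}[Proof of Theorem \ref{thm_green}]
As before, it suffices to treat $T<\infty$. Scale so that $d(x,y)=1$. By \eqref{heat} we always have $G_T(x,y)\leq C/\theta$. So we may assume that $1-\theta<\eps_0$ and $\sqrt T\geq100L$. Take any $\eps\in(1-\theta,\eps_0]$. Then \eqref{vol} holds for all centers in $B(x,\sqrt T)$ and all radii up to $\sqrt T$.

We first show that
\begin{equation}\label{key}
\int_{B(x,1/2)}d_x^{2-n}\,d\mu_y\leq C\eps .
\end{equation}
Apply Proposition \ref{prop_dist} with $p=x$, and let $F=\bar d(\cdot,y)^2$. This function is smooth on $\BB_{10}$ and $\|F\|_{C^2}\leq C$. Along a $\bar g$-geodesic from $y$, the shape operator of the distance spheres is $S=r^{-1}I+O(\sqrt\eps\,r)$. The Riccati equation gives
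\[
\Big(r^2\big(\tr S-\tfrac{n-1}{r}\big)\Big)'=-r^2\big(\Ric_{\bar g}(\partial_r,\partial_r)+|S-r^{-1}I|^2\big)=O(\eps r^2).
\]
Hence $\Delta_{\bar g}F=2n+O(\eps)$. Since $\Delta_gF=g^{ij}\partial_i\partial_jF$ and $\Delta_{\bar g}z^i=O(\eps)$, the function $f=d_y^2-F$ satisfies
\[
|f|\leq C\eps,\qquad-\Delta_gf=\mu_y+O(\eps+|a-\bar a|)
\]
on $B(x,1)$. Green's representation at $x$ on this ball, together with \eqref{GO}, yields
\[
\int_{B(x,1/2)}d_x^{2-n}d\mu_y\leq C\sup|f|+C\int_{B(x,1)}d_x^{2-n}(\eps+|a-\bar a|)\,dV .
\]
Since $d_x^{2-n}$ is bounded in $L^{n/(n-1)}(B(x,1))$, this proves \eqref{key}.

Now let $R=\sqrt T/4$ and $\Omega=B(y,R)$. The function $G_T(\cdot,y)-d_y^{2-n}$ has Laplacian $c_np_T(\cdot,y)-\sigma_y\geq-\sigma_y$. By \eqref{heat} it is at most $CR^{2-n}$ on $\partial\Omega$. The maximum principle and \eqref{GO} give
\[
G_T(x,y)-1\leq CR^{2-n}+C\int_\Omega d_x^{2-n}\,d\sigma_y .
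\]
The integral over $B(x,1/2)$ is at most $C\eps$ by \eqref{key}. The remaining part is at most $C\sigma_y(\Omega)\leq C\eps$ by \eqref{mass}. As $R^{2-n}\leq C\eta(1/4T)$, letting $\eps\searrow1-\theta$ proves the theorem.
\end{proof}

\section{Sharpness and an application}\label{sec_app}

\subsection{Sharpness of the constants}

\begin{proof}[Proof of Proposition \ref{prop_sharp}]
(i) We adapt the spherical shell example of \cite{BPP}. In $\R^n$, take spheres about $x_0$ with radii $r_1<\dots<r_N$, and give each the uniform measure of mass $1/N$. By Newton's theorem the energy is
\[
N^{-2}\sum_{i,j}\min\{1,r_j/r_i\}^{n-2}.
\]
This tends to $(N+1)/2N$ as the ratios of consecutive radii tend to infinity. Transplant this configuration to a tiny scale in normal coordinates at $x_0\in M$. We obtain sets that are hit with probability one and have capacity at least $2-\delta$, for any $\delta>0$.

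(ii) The entrance decomposition \eqref{entrance}, with $G$ in place of $U$, gives $\Lambda(M)\leq\sup d^{n-2}G$. For the converse, let $A=\overline{B(y,r)}$ with $r\to0$. The function $G(\cdot,y)$ is harmonic outside $A$, vanishes at infinity, and equals $(1+o(1))r^{2-n}$ on $\partial A$. Hence
\[
\PP_{x_0}[\tau_A<\infty]=(1+o(1))r^{n-2}G(x_0,y).
\]
In normal coordinates at $y$ one sees that $\Capa_K(A)=(1+o(1))(r/d(x_0,y))^{n-2}$. This proves the formula for $\Lambda(M)$. The two inequalities follow from the limit $d^{n-2}G\to1/\theta$ of \cite{CM,LTW} and from Theorem \ref{thm_green}.

(iii) Let $Z$ be the flat two-dimensional cone of angle $2\pi\theta$. Let $x,y\in Z$ lie on opposite rays at distance $1$ from the tip, so that $d=d(x,y)=2\sin(\pi\theta/2)$. The heat kernel of $Z$ is given by Carslaw's formula \cite{Car}, which at these points reads
\begin{align*}
4\pi t\,p^Z_t(x,y)&=\theta^{-1}e^{-1/2t}\sum_{j\in\mathbb Z}(-1)^jI_{|j|/\theta}(1/2t)\\
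&=2e^{-d^2/4t}-\int_0^\infty e^{-\cosh^2(\xi/2)/t}\kappa(\xi)\,d\xi,
\end{align*}
where
\[
\kappa(\xi)=\frac{-\sin(\pi/\theta)}{\pi\theta\,(\cosh(\xi/\theta)+\cos(\pi/\theta))}.
\]
The second line follows from the first by Schl\"afli's integral for the Bessel function $I_\nu$. For $\frac12<\theta<1$ we have $\kappa>0$, and letting $t\to\infty$ shows that $\int_0^\infty\kappa=2-\theta^{-1}$. Hence the heat kernel of $Z\times\R^{n-2}$ between $(x,0)$ and $(y,0)$ is at least $2q_t(d)-(2-\theta^{-1})q_t(2)$. Integrating in $t$ gives
\[
d^{n-2}G\geq2-(2-\theta^{-1})\sin^{n-2}(\pi\theta/2).
\]
Round off the tip of $Z$ to get a smooth surface $\Sigma$ of nonnegative curvature, and let $M=\Sigma\times\R^{n-2}$. Its asymptotic volume ratio is $\theta$. Its blow-downs converge to $Z\times\R^{n-2}$, and so do their heat kernels \cite{Din}. The assertion follows from Fatou's lemma, part (ii), and the scale invariance of $\Lambda(M)$.
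\end{proof}

\subsection{Linear stability of Euclidean volume growth}

\begin{proof}[Proof of Theorem \ref{thm_GH}]
We may assume that $r=1$ and that $\eps=1-\theta$ is positive and small. Then \eqref{vol} holds for all balls. Let $u$ be a chart at scale $R=\eps^{-1/2}$ about $p$, and write $a=k-h$ as in Lemma \ref{lem_split}. On $B(p,400)$ we have $|k|\leq C\sqrt\eps$ and $|\nabla k|\leq C\eps$.

Split $h=h'+h''$, where $h'$ is the potential of the restriction of $m$ to $B(p,1000)$. The proof of Lemma \ref{lem_split} gives $\|h'\|_{L^2(B(p,400))}\leq C\eps$. Summing \eqref{GO} and \eqref{morrey} over dyadic annuli, we get on $B(p,400)$
\[
|h''|\leq C\eps\log R,\qquad|\nabla h''|\leq C\eps\sum_{j\geq0}2^{-j}\leq C\eps .
\]
Thus $a_0=(k-h'')(p)$ is small, and $\|a-a_0\|_{L^2(B(p,400))}\leq C\eps$.

By this and \eqref{morrey}, $(I+a_0)^{-1/2}u$ is a chart at scale $100$ whose matrix $a$ has $L^2$ norm $O(\eps)$, rather than just $O(\sqrt\eps)$. For this chart $|\bar a|\leq C\eps$. So Proposition \ref{prop_dist} gives
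\[
\big|d(x,y)-|x-y|\big|\leq C\eps\qquad\text{for }x,y\in\BB_{10}.
\]
In particular $\BB_{1-C\eps}\subseteq B(p,1)\subseteq\BB_{1+C\eps}$, and the estimate follows.

For optimality, take four equally spaced points of the cone $Z$ at distance $\frac12$ from the tip. They form a quadrilateral with sides $\sin(\pi\theta/4)$ and diagonals $\sin(\pi\theta/2)$. The sum of the squared diagonals exceeds the sum of the squared sides by
\[
2\cos(\pi\theta/2)\big(1-\cos(\pi\theta/2)\big),
\]
which is comparable to $1-\theta$ for $\theta\in(\frac12,1)$. For four points in $\R^n$ this difference is never positive. Hence large balls in $\Sigma\times\R^{n-2}$ satisfy $d_{GH}(B(p,r),\BB_r)\geq C^{-1}(1-\theta)r$.
\end{proof}

\end{document}
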